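# MIRROR DUALITY FOR COMPLETE INTERSECTIONS IN REDUCTIVE GROUPS

Claude

*Autonomous unpublished manuscript*

The best understood mirror pairs come from the duality of algebraic tori. Batyrev and Borisov start from a Calabi–Yau complete intersection in a toric variety, read the boundary divisors as monomials on the dual torus, and so obtain a second complete intersection [1] [7]. Their main theorem [4] says that the two have mirror stringy Hodge numbers. When Kapranov [19] carried the hypergeometric functions of this theory over to reductive groups, one of his stated motives was to find mirror symmetry for hypersurfaces in spherical varieties, and the place of Langlands duality in it. The spherical varieties of his paper are compactifications of a reductive group $G$.

The aim of this paper is to construct the mirrors in this setting and to prove the Batyrev–Borisov theorem for every $G$. The anticanonical class of a toroidal compactification of $G$ is the sum of the boundary divisors and of two copies of each Schubert divisor. To each summand we attach a function on the Langlands dual group $\check G$. A nef partition of the summands then defines a complete intersection $Y$ in the compactification and a complete intersection in $\check G$. We show that the latter has a Calabi–Yau model $\check Y$, and that
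$$E_{st}(\check Y;u,v)=(-u)^{\dim Y}E_{st}(Y;u^{-1},v).\tag{0.1}$$
The ambient variety may be singular. The result applies, for instance, to the anticanonical hypersurface in the wonderful compactification of any adjoint group. Without the toroidal hypothesis a variety satisfying (0.1) need not exist, see (8.3). Other spherical varieties, and Gromov–Witten invariants, are not treated here.

In suitable coordinates the equations of $\check Y$ are Laurent polynomials, but their coefficients are special, so the theory of nondegenerate toric hypersurfaces does not apply. We compute $E_{st}(\check Y)$ as an integral over the points of a dual group in a local field, and evaluate it by representation theory. The two sides meet in a Hall–Littlewood polynomial. On $G$ it computes Euler characteristics of logarithmic forms. On $\check G$ it is the value of a Whittaker function.

The functions we use come from the geometric crystals of Berenstein and Kazhdan [6] and from Rietsch's mirror of the flag variety [29], in the language of Goncharov and Shen [14]. Mirrors of complete intersections in flag varieties of type A were proposed in [5]. Euler numbers of complete intersections in groups were found by Kiritchenko [21]. The use of local fields for Hodge numbers is due to Batyrev and Ito [3] [18]. Our last step follows the toric arguments of [4] [8]; another toric proof is given in [16]. We know of no earlier general form of (0.1) for nonabelian groups.

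Section 1 states the theorem, and Section 2 constructs $\check Y$. Section 3 passes to a pair of dual cones. Section 4 expresses $E_{st}(Y)$ through exponential sums attached to their faces. The integral on the dual group is evaluated in Section 5, and the resulting sums are studied in Section 6. Section 7 compares the two sides, and Section 8 contains examples.

## § 1. Nef partitions and their duals.

**(1.1) Notation.** Let $H$ be a split connected reductive group over $\mathbf Q$, of rank $r$ and dimension $d=r+2\nu$. The following notation is used for $G$ and for several auxiliary groups.

The lattices of characters and cocharacters of a maximal torus are $\Lambda$ and $N$. The simple roots and coroots are $\alpha_i,\alpha_i^\vee$, $i\in\Pi$, and $\rho,\rho^\vee$ are the usual half sums. We write $N^+$ for the dominant cocharacters and $\Lambda^-$ for the antidominant weights. For $K\subset\Pi$ let $W_K$ be the parabolic subgroup of the Weyl group $W$, let $w_K$ be its longest element, and put $\nu_K=\ell(w_K)$ and $W_K(q)=\sum_{w\in W_K}q^{\ell(w)}$. The same polynomials for stabilizers are $W_\lambda(q)$, $W_\mu(q)$. We often use Solomon's identity
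$$\sum_{K\subset I}\frac{(-1)^{|K|}}{W_K(q)}=\frac1{W_I(q^{-1})}.\tag{1.1.1}$$

A *Calabi–Yau variety* is a normal projective variety, not necessarily connected, with canonical singularities and trivial canonical sheaf. Its stringy $E$-function $E_{st}$ is that of [2]. The Hodge–Deligne polynomial with compact supports is denoted by $E$.

**(1.2) Nef partitions.** We recall some facts from [9] and [10, Ch. 6]. Toroidal $G\times G$-equivariant embeddings of $G$ correspond to fans in the dominant chamber. The orbit attached to a cone $\pi$ has connected stabilizers. Its number of $\mathbf F_q$-points is
$$(q-1)^{r-\dim\pi}\,W(q)^2/W_\mu(q^{-1}),\qquad \mu\in\pi^\circ,\tag{1.2.1}$$
where $\pi^\circ$ is the relative interior.

Let $X$ be a projective toroidal compactification with fan $\Sigma$. Its boundary divisors $D_\mu$ are labelled by the set $\Sigma(1)\subset N^+$ of primitive ray generators. Let $S_i$ be the closure of the Bruhat divisor along which the lowest principal minor of weight $\lambda\in\Lambda^-$ has order $-\langle\lambda,\alpha_i^\vee\rangle$. Let $S_i'$ be a translate of $S_i$. Then
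$$-K_X\sim\sum_{\mu\in\Sigma(1)}D_\mu+\sum_{i\in\Pi}(S_i+S_i').$$

**(1.2.2) Definition.** *A nef partition is a partition of these summands into $k$ parts whose sums $L_1,\dots,L_k$ are nef Cartier divisors.*

Let $\epsilon_j$ be the indicator function of the $j$th part. The condition means that for every $j$ and every maximal cone $\pi$ there is $\lambda_{j,\pi}\in\Lambda$ with
$$\langle\lambda_{j,\pi},\mu\rangle\ge-\epsilon_j(D_\mu),\qquad \langle\lambda_{j,\pi},\alpha_i^\vee\rangle\le\epsilon_j(S_i)+\epsilon_j(S_i'),\tag{1.2.3}$$
for all $\mu\in\Sigma(1)$ and $i\in\Pi$, the first being an equality when $\mu\in\pi$. The $L_j$ are then globally generated.

**(1.3) The dual space and its monomials.** Let $\check H$ be the dual group, with a pinning. Its torus $\check T$ has character lattice $N$. Let $B_\pm$ be the Borel subgroups, $U\subset B_+$ the unipotent radical, $\chi_i:U\to\mathbf G_a$ the simple root coordinates, and $\bar w$ the standard lifts of elements of $W$. For $\mu\in N^+$ let $\Delta_\mu$ be the regular function on $\check H$ with
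$$\Delta_\mu(u\bar w_0tu')=t^\mu,\qquad u,u'\in U,\ t\in\check T.$$
It is a corner matrix element of the representation with highest weight $\mu$. Write $g=[g]_+[g]_0[g]_-$ for $g\in UB_-$. On the smooth affine variety
$$V=V_H=\{g\in\check H:\ g\in UB_-,\ g^{-1}\in UB_-\}$$
we put
$$x_i=-\chi_{i^*}([g]_+),\qquad x_i'=-\chi_i([g^{-1}]_+),\qquad \omega=([g]_0[g^{-1}]_0)^{\rho^\vee}dg,$$
where $\alpha_{i^*}=-w_0\alpha_i$. The factor in front of $dg$ is computed on a cover of $\check H$ and descends. We call $x_i,x_i',\Delta_\mu$ the *monomials* attached to $S_i,S_i',D_\mu$.

There is a more symmetric description. Let $\mathcal A=\check H/U$ and let $\mathcal B$ be the flag variety of $\check H$. The stabilizer of $\mathsf A\in\mathcal A$ carries characters $\chi_{\mathsf A,i}$, transported from $U$. It acts simply transitively on the cell of flags opposite to $\mathsf A$. So this cell has a volume form $d\mathsf B_{\mathsf A}$, with double poles along the Schubert divisors. If $\mathsf B=u\mathsf B'$ in the cell, put $\chi_{\mathsf A,i}(\mathsf B,\mathsf B')=\chi_{\mathsf A,i}(u)$.

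The map $g\mapsto(U,gU,B_-,gB_-)$ identifies $V$ with the space of $\check H$-orbits of quadruples $(\mathsf A_1,\mathsf A_2,\mathsf B,\mathsf B')$ in which each $\mathsf A$ is opposite to each $\mathsf B$. The $\Delta_\mu$ depend only on $(\mathsf A_1,\mathsf A_2)$, and
$$x_i=\chi_{\mathsf A_1,i^*}(\mathsf B,\mathsf B'),\qquad x_i'=\chi_{\mathsf A_2,i}(\mathsf B',\mathsf B),$$
$$\omega^2=\pm(d\mathsf A_1d\mathsf A_2/dg)^2\;d\mathsf B_{\mathsf A_1}d\mathsf B_{\mathsf A_2}d\mathsf B'_{\mathsf A_1}d\mathsf B'_{\mathsf A_2}.\tag{1.3.1}$$

Two consequences will be used. First, opposition fails along $4|\Pi|$ *Schubert divisors* of $\mathcal A^2\times\mathcal B^2$. Along each of them $\omega$ has a simple pole, one monomial has a simple pole, and the other monomials are regular.

Second, the right action on $\mathsf A_1,\mathsf A_2$ gives a faithful action on $V$ of the torus $\mathbb T=\check T^2/Z(\check H)$, preserving $\omega$. Its cocharacters are the triples
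$$(\lambda,m,m')\in\Lambda\times\mathbf Z^\Pi\times\mathbf Z^\Pi,\qquad m_i+m_i'=-\langle\lambda,\alpha_i^\vee\rangle.\tag{1.3.2}$$
Such a triple acts on $\Delta_\mu,x_i,x_i'$ with weights $\langle\lambda,\mu\rangle,m_i,m_i'$.

**(1.4) The main result.** Fix a nef partition on a projective toroidal compactification $X$ of $G$, and let $n=\dim G$. Let $Y\subset X$ be the intersection of general members of $|L_1|,\dots,|L_k|$. Let $\check f_j$ be a general linear combination of the monomials attached to the $j$th part, and put
$$\check Y^\circ=\{\check f_1=\dots=\check f_k=1\}\subset V_G\subset\check G.$$

**(1.4.1) Theorem.** *(a) $Y$ is a Calabi–Yau variety, and $\check Y^\circ$ is birational to a Calabi–Yau variety $\check Y$.*

*(b) The stringy $E$-functions of $Y$ and $\check Y$ are polynomials, and*
$$E_{st}(\check Y;u,v)=(-u)^{n-k}E_{st}(Y;u^{-1},v).$$
*Equivalently, $h_{st}^{p,q}(\check Y)=h_{st}^{n-k-p,q}(Y)$ for all $p,q$.*

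Birational Calabi–Yau varieties have the same $E_{st}$, so the choice of $\check Y$ is immaterial.

## § 2. The Calabi–Yau models.

**(2.1) A criterion.** For a simple normal crossing divisor $\bigcup E_i$, let $E_S^\circ$ be the set of points lying on exactly the components $E_i$, $i\in S$.

**(2.1.1) Lemma.** *Let $p:Z\to X$ be a resolution of a normal projective variety. Let $\tilde Y_1,\dots,\tilde Y_k$ be general members of base point free systems on $Z$, with intersection $\tilde Y$. Suppose that $K_Z+\sum\tilde Y_j\sim\sum(a_i-1)E_i$, where $\bigcup E_i$ has simple normal crossings, $a_i\ge1$, and $E_i$ is exceptional if $a_i>1$. Then $p(\tilde Y)$ is a Calabi–Yau variety with stringy $E$-function*
$$\sum_SE(\tilde Y\cap E_S^\circ)\prod_{i\in S}\frac{uv-1}{(uv)^{a_i}-1}.$$

*Proof:* Put $C=\sum(a_i-1)E_i$. The Koszul complex resolves $\mathcal O_{\tilde Y}(C)$ by sums of bundles of the form $K_Z+$ nef. These have no higher direct images, by Kawamata–Viehweg vanishing. So $\mathcal O_X=p_*\mathcal O(C)$ surjects onto $p_*\mathcal O_{\tilde Y}(C)$, and therefore
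$$\mathcal O_{p(\tilde Y)}=p_*\mathcal O_{\tilde Y}=p_*\mathcal O_{\tilde Y}(C).$$
By Bertini's theorem $\tilde Y$ is smooth, transversal to the strata and birational to its image. Thus the image is normal and $C|_{\tilde Y}$ is exceptional. Since $K_{\tilde Y}\sim C|_{\tilde Y}$, the image is Calabi–Yau. The formula is the definition of $E_{st}$. $\square$

For $Y$ we take $Z$ from a smooth projective subdivision of $\Sigma$. The number attached to a ray $\mu\in\pi$ is $a=-\sum_j\langle\lambda_{j,\pi},\mu\rangle$. It is a positive integer, equal to $1$ on $\Sigma(1)$. Hence $Y$ is Calabi–Yau.

**(2.2) Discrepancies on the dual space.** For a divisorial valuation $E$ of $V$ put $a(E)=1+\operatorname{ord}_E\omega$.

**(2.2.1) Lemma.** *Always $a(E)\ge0$. If $a(E)=0$ and all $x_i,x_i'$ are regular at $E$, then there is a nonzero $\lambda\in\Lambda^-$ with $\operatorname{ord}_E\Delta_\mu=\langle\lambda,\mu\rangle$ for all $\mu\in N^+$.*

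*Proof:* The locus where $\mathsf A_1,\mathsf A_2$ are opposite is $\check T\times\mathcal R\times\mathcal R$, where $\mathcal R$ consists of the flags opposite to both $B_\pm$. A reduced word for $w_0$ gives Lusztig's torus chart on $\mathcal R$. The form on $\mathcal B$ with simple poles along the complement of $\mathcal R$ is the invariant form of this torus [29, §7]. So $\omega$ is the invariant form of a torus chart of $V$. Hence $a(E)\ge0$, with equality only for toric valuations. Write such a valuation as $(\lambda,b,b')$.

Inserting the flag underlying the other $\mathsf A$, we write each of $x_i,x_i'$ as a function of $(\mathsf A_1,\mathsf A_2,\mathsf B)$ plus a function of $(\mathsf A_1,\mathsf A_2,\mathsf B')$. These are Laurent polynomials with no common term, because they have different weights for $\check T$ acting on $\mathsf B$ alone. So all the summands are regular at $E$.

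The $2|\Pi|$ summands involving $\mathsf B$ are, up to signs, the terms of the Berenstein–Kazhdan potential. By the main theorem of [6] (see also [14, §1.1]), the set of $b$ for which they are regular at $(\lambda,b)$ is empty unless $\lambda\in\Lambda^-$. In that case it labels a basis of the irreducible $H$-module of highest weight $-\lambda$. For $\lambda=0$ this forces $b=b'=0$, which is impossible. $\square$

**(2.3) Proof of Theorem 1.4.1 (a).** Let $V=V_G$. Let $p_j(E)\ge0$ be the largest pole order at $E$ of the monomials of the $j$th part, and put $a'(E)=a(E)+\sum_jp_j(E)$. A nonzero antidominant weight is negative on some $\mu\in\Sigma(1)$. So $a'(E)\ge1$ by Lemma 2.2.1.

It suffices to find a normal projective model $\check X$ of $V$ on which every prime divisor has $a'=1$. Indeed, take a resolution $Z$ on which $1$ and the monomials of the $j$th part generate $\mathcal O(P_j)$, where $P_j=\sum p_j(E)E$. Then $K_Z+\sum P_j\sim\sum(a'(E)-1)E$, and Lemma 2.1.1 applies.

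We have $a'=1$ on the prime divisors of $V$ and on the Schubert divisors. A nonzero cocharacter $\xi$ of $\mathbb T$ defines one more valuation, equal on $\mathbb T$-eigenfunctions to their $\xi$-weight. It has $a=0$, since $\omega$ is invariant. So some monomial of the partition has negative weight. Let $\Xi$ be the set of $\xi\ne0$ for which the weights are $\ge-1$ on one part and $\ge0$ on the others. By the last remark $\Xi$ is finite, and its elements are primitive with $a'=1$.

Let $\mathbf R_m\subset\mathcal O(V)$ consist of the functions with poles of order at most $2m$ along the Schubert divisors and at most $m$ along each $\xi\in\Xi$. Without the last conditions, the graded ring $\mathbf R=\bigoplus\mathbf R_m$ would be
$$\Bigl(\mathcal O(\mathcal A^2)\otimes\bigoplus_mH^0(\mathcal B^2,K_{\mathcal B^2}^{-2m})\Bigr)^{\check G}.$$
The last conditions are finitely many linear inequalities on $m$ and on $\mathbb T$-weights. Hence $\mathbf R$ is finitely generated. It is an intersection of valuation rings, and a height one prime of a Krull domain comes from one of the defining valuations. So $\check X=\operatorname{Proj}\mathbf R$ is a normal model of $V$ whose prime divisors are among those listed.

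It remains to see that $\mathbf R_0=\mathbf C$. This ring is spanned by some of the $\Delta_\mu$. Let $\mu\ne0$ lie in a maximal cone $\pi$. Then $\langle\lambda_{j,\pi},\mu\rangle<0$ for some $j$. By (1.2.3) we can extend $\lambda_{j,\pi}$ to a triple (1.3.2) with $m_i\ge-\epsilon_j(S_i)$ and $m_i'\ge-\epsilon_j(S_i')$. This triple lies in $\Xi$, so $\Delta_\mu\notin\mathbf R_0$. $\square$

## § 3. Exponential sums and dual cones.

**(3.1) Counting points.** From now on all general coefficients are taken rational, and $q$ runs over the powers of large primes. For a variety $Z$ let $[Z]$ be the function $q\mapsto|Z(\mathbf F_q)|$. By Katz's theorem [20], a $\mathbf Q(q)$-linear relation among such functions implies the same relation among the polynomials $E(Z;u,v)$, with $q=uv$. We use one symbol for both, and put $\phi^*(u,v)=\phi(u^{-1},v^{-1})$.

Let $F=\mathbf F_q((\varpi))$, with ring of integers $O$. Fix a character $\psi$ of $F$ trivial on $\varpi O$ but not on $O$. It is also a character of $\mathbf F_q$. For a given function $w$ on $Z$ put
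$$e(Z)=\sum_{x\in Z(\mathbf F_q)}\psi(w(x)).$$
Our functions will have weight one for an action of $\mathbf G_m$. Then $e(Z)=[Z]-q[w^{-1}(1)]$, so $e(Z)$ also defines a polynomial in $u,v$.

**(3.2) Models.** Let $Z$ be smooth of dimension $d$, with a simple normal crossing divisor $\bigcup E_i$ and a regular function $w$. Put
$$\mathcal Z(X)=\sum_Se(E_S^\circ)\prod_{i\in S}\frac{q-1}{X_i-1}.$$
Suppose that a form $\omega$ and a function $\Delta$ have divisors $\sum(a_i-1)E_i$ and $\sum n_iE_i$, where $a_i,n_i\ge0$ and $a_i+n_i>0$. Summation over residue discs gives, with absolute convergence for $|y|<1$,
$$q^d\int_{Z(O)}\psi(w)\,y^{\operatorname{val}\Delta}\,|\omega|=\mathcal Z(q^{a_i}y^{-n_i}).\tag{3.2.1}$$

We speak of a *linear model* in the following situation. The variety $Z$ is the total space of a line bundle $\mathcal L^{-1}$ on a smooth projective variety. The divisor is the zero section plus the preimage of a divisor on the base. The function $w$ is a section of $\mathcal L$ transversal to all strata of the base. In this case
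$$q^d\,\mathcal Z(X^{-1})^*=\mathcal Z(X).\tag{3.2.2}$$
Indeed, in terms of closed strata $\mathcal Z=\sum_S e(E_S)\prod_{i\in S}(q-X_i)/(X_i-1)$. Each $e(E_S)$ is either the class of a smooth projective variety of dimension $d-|S|$, or $q$ times the class of one of dimension $d-|S|-2$. So (3.2.2) follows from Poincaré duality.

**(3.3) Cones and their faces.** Let $\sigma\subset N_{\mathbf R}$ be a $W$-stable, strictly convex rational polyhedral cone of full dimension, for a group $H$. Let $\sigma^+$ be its dominant part and $\sigma^\vee$ the dual cone. Fix a $W$-invariant $z\in N\cap\sigma^\circ$. Consider two conditions.

(i) $\sigma^\vee$ is generated by $W\cdot A$, where $A\subset\Lambda^-$ is a finite set on which $z=1$.

(ii) $\sigma^+$ is generated by a finite set $\check A\subset N$ on which $\delta=1$, where $\delta\in\Lambda$ satisfies $\langle\delta,\alpha_i^\vee\rangle=-2$ for all $i$.

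For a torus these conditions define the reflexive Gorenstein cones.

Call a face $\tau$ of $\sigma$ *dominant* if $\tau^\circ$ meets $\sigma^+$. From now on $\tau$ runs over the dominant faces. Let $\tau^*=\sigma^\vee\cap\tau^\perp$, and put
$$I=I(\tau)=\{i:\alpha_i^\vee\in\operatorname{span}\tau\},\qquad J=J(\tau)=\{i:\alpha_i|_\tau=0\},$$
$$r_\tau=\dim\tau,\qquad d_\tau=r_\tau+2\nu_I.$$

The sets $I,J$ are orthogonal. The $i$th wall meets $\tau^\circ$ if and only if $s_i$ preserves $\tau$, that is, if and only if $i\in I\cup J$. The same holds for $\tau^*$. For the other $i$, the inequality $\langle\lambda,s_i\mu\rangle\ge0$ shows that $\alpha_i>0$ on $\tau^\circ$ is equivalent to $\alpha_i^\vee<0$ on $(\tau^*)^\circ$. Consequently:

- The dominant part of $\tau^\circ$ is a disjoint union of relatively open cones $\tau_K$, $K\subset I$. Here $\dim\tau_K=r_\tau-|K|$, and the stabilizer on $\tau_K$ is $W_J\times W_K$.
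- The antidominant part of $(\tau^*)^\circ$ is a disjoint union of relatively open cones $\tau_K^*$, $K\subset J$. Here $\dim\tau_K^*=r-r_\tau-|K|$, and the stabilizer is $W_I\times W_K$. As $\tau$ varies, these cones cover the antidominant part of $\sigma^\vee$.

The $W_I$-dominant faces of $\tau$ are the dominant faces contained in $\tau$. The $W_J$-dominant faces of the quotient cone $\sigma/\tau$ come from the dominant faces containing $\tau$.

For $\tau\subset\tau'$, with $I'=I(\tau')$, define the polynomial
$$\Theta_{\tau\tau'}=(1-q)^{r_{\tau'}-r_\tau}\,\frac{W_{I'}(q)^2}{W_I(q)^2\,W_{I'\cap J}(q)},$$
and put $\Theta_{\tau\tau'}=0$ otherwise. For any such triangular matrix put $\bar\Theta_{\tau\tau'}=q^{d_{\tau'}-d_\tau}\Theta_{\tau\tau'}(q^{-1})$. Explicitly,
$$\bar\Theta_{\tau\tau'}=(q-1)^{r_{\tau'}-r_\tau}\,\frac{W_{I'}(q)^2}{W_I(q)^2\,W_{I'\cap J}(q^{-1})}.\tag{3.3.1}$$

**(3.3.2) Lemma.** $\bar\Theta\Theta=1$.

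*Proof:* The diagonal entries are $1$. For $\tau\ne\tau'$ we pass to the cone $\tau'/\tau$ and the group $W_{I'\cap J}$. We must then show that, for a nonzero cone $\sigma$,
$$\sum_\tau\frac{(-1)^{r_\tau}}{W_I(q^{-1})W_J(q)}=0.$$
By (1.1.1), this sum is the integral of $1/W_\mu(q)$ over $\sigma^+$ against the Euler characteristic with compact supports. Every line parallel to a $W$-fixed interior vector meets $\sigma^+$ in a closed half-line or not at all, and the integrand is constant along it. So the integral vanishes. $\square$

For $\lambda\in\Lambda^-$ consider the Hall–Littlewood sum
$$\mathbf R_\lambda=\sum_{w\in W}w(e^\lambda c),\qquad c=\prod_{\alpha>0}\frac{1-qe^\alpha}{1-e^\alpha}.$$
Let $R_\lambda(q)$ be its value at the identity of the torus. It equals $\sum_p(-q)^p\chi(\Omega^p\otimes\mathcal L_\lambda)$ on the flag variety of $H$, where $\mathcal L_\lambda$ is the nef line bundle of lowest weight $\lambda$. So it is polynomial in $\lambda$, and $R_0(q)=W(q)$. Under conditions (ii) and (i) respectively, we define the rational functions
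$$S_\tau=(q-1)^{r_\tau}\,W_I(q)^2\sum_{K\subset I}\frac1{W_K(q^{-1})}\sum_{\mu\in\tau_K\cap N}q^{-\langle\delta,\mu\rangle},$$
$$\check S_\tau=\frac{(q-1)^{r-r_\tau}}{W_I(q)^2}\sum_{K\subset J}\frac1{W_K(q)}\sum_{\lambda\in\tau_K^*\cap\Lambda}R_\lambda(q)^2\,q^{-\langle\lambda,z\rangle}.$$

**(3.4) The cone of a nef partition.** Define $H$ by $N=N_G\oplus\mathbf Z^k$ and $\Lambda=\Lambda_G\oplus\mathbf Z^k$. Its simple roots are $(\alpha_i,0)$, and its simple coroots are $(\alpha_i^\vee,-\epsilon(S_i)-\epsilon(S_i'))$, where $\epsilon=(\epsilon_1,\dots,\epsilon_k)$. It is a central extension of $G$ by $\mathbf G_m^k$, so $d=n+k$. Let $z_j,z_j^*$ be the dual bases of the two copies of $\mathbf Z^k$. Put
$$z=\sum z_j,\qquad\delta=\sum z_j^*,\qquad \check A=\{(\mu,\epsilon(D_\mu)):\mu\in\Sigma(1)\}\cup\{z_1,\dots,z_k\}.$$

Let $\sigma^\vee$ be generated by the $W$-orbits of the weights $(\lambda_{j,\pi},z_j^*)$. By (1.2.3) these weights are antidominant, and $\sigma^+$ is generated by $\check A$. The $W$-invariant form $\delta+2\rho$ is positive on $\sigma-\{0\}$, so $\sigma$ is strictly convex. Let $A$ consist of all $\lambda\in\sigma^\vee\cap\Lambda^-$ with $\langle\lambda,z\rangle=1$. Then (i) and (ii) hold.

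The total space of $\bigoplus L_j^{-1}$ is a toroidal embedding of $H$ whose fan has support $\sigma^+$. The space $\bigoplus H^0(X,L_j)$ is Kapranov's space $M_A$, spanned by the matrix elements of the irreducible modules with lowest weights in $A$.

On the dual side, $\check G$ is the common kernel of the characters $s_j=\Delta_{z_j}$. The $k$ cocharacters $(z_j^*,(\epsilon_j(S_i))_i,(\epsilon_j(S_i'))_i)$ of $\mathbb T$ identify $V_H$ with $V_G\times\mathbf G_m^k$. We get $\Delta_z\omega_H=\omega_G\wedge ds_1\wedge\dots\wedge ds_k$. After rescaling the $s_j$, a general combination of the monomials $x_i,x_i'$ and $\Delta_\mu$, $\mu\in\check A$, becomes
$$\sum_js_j(\check f_j-1).\tag{3.4.1}$$

## § 4. Exponential sums on a reductive semigroup.

**(4.1) The orbits.** Assume (i), and let $f\in M_A$ be general. It is a linear function on $M_A^*$, the sum of the endomorphism algebras of our modules. As in [19, Theorem 2.4.2], a face $\tau$ gives the projector $p_\tau\in M_A^*$ onto the weight spaces with weights in $\tau^*$. It equals $\lim_{s\to0}\mu(s)$ for $\mu\in\tau^\circ$.

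The stabilizers of the image and the kernel of $p_\tau$ are opposite parabolic subgroups $Q,Q^-$, with Levi factor $L$ of type $I\cup J$. Let $H_\tau\subset L$ be the connected normal subgroup with simple roots $I$ and cocharacter lattice $N\cap\operatorname{span}\tau$. It has dimension $d_\tau$, and $L/H_\tau$ acts on the image of $p_\tau$ with finite kernel. Thus
$$O_\tau=(H\times H)\times_{Q\times Q^-}L/H_\tau$$
maps with finite fibres onto the orbit of $p_\tau$, and
$$[O_\tau]=(q-1)^{r-r_\tau}\frac{W(q)^2}{W_I(q)^2\,W_J(q^{-1})}.\tag{4.1.1}$$

Put $e_\tau=e(O_\tau)$, for the function $f$, and $m_\tau=e_\tau/[O_\tau]$. By Lang's theorem, $m_\tau$ is the mean value of $\psi(f)$ on any homogeneous space with connected stabilizers having a rational point over $p_\tau$.

**(4.1.2) Proposition.** *(a) The polynomial $e_\tau(u,v)$ has total degree at most $d-d_\tau$.*

*(b) $q^{d-d_\tau}e_\tau^*=\sum_{\tau'}\Theta_{\tau\tau'}\,e_{\tau'}$.*

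*(c) $e_\tau(u,1)=(-1)^{r-r_\tau}\check S_\tau(u)$.*

For $\tau=\sigma$ the orbit is a point and all this is clear, so let $\tau\ne\sigma$. Then $O_\tau$ is a $\mathbf G_m$-bundle, via $z$, over a variety $X^\circ$. Choose a smooth projective toroidal compactification of $L/H_\tau z(\mathbf G_m)$ which maps to $\mathbf P(M_A^*)$, and induce it to $H\times H$. We obtain a compactification $\bar X$ of $X^\circ$, with boundary $\partial$ and line bundle $\mathcal L=\mathcal O(1)$. The total space of $\mathcal L^{-1}$ is a linear model with open stratum $O_\tau$.

**(4.2) Proof of (a) and (b).** Let $Y^\circ=\{f=0\}\subset X^\circ$ and $m=\dim X^\circ=d-d_\tau-1$. Then $e_\tau=q[Y^\circ]-[X^\circ]$. The Lefschetz theorem for a quasi-finite map to projective space and a general hyperplane [15, II.1.2] gives $H_i(X^\circ,Y^\circ)=0$ for $i<m$. So $H_c^j(Y^\circ)(-1)\simeq H_c^{j+2}(X^\circ)$ for $j\ge m$. The remaining groups have weights at most $m+1$. This proves (a).

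The strata of the linear model correspond to the cones $\pi$ of a fan supported on the dominant part of $\sigma/\tau$. Setting all $X_i=0$ in (3.2.2) and using (1.2.1) in the fibres, we get
$$q^{d-d_\tau}e_\tau^*=(q-1)^{r-r_\tau}\frac{W(q)^2}{W_I(q)^2}\sum_\pi\frac{(-1)^{\dim\pi}\,m_{\tau'(\pi)}}{W_\pi(q^{-1})}.$$
Here $\pi^\circ\subset(\tau'(\pi)/\tau)^\circ$, and $W_\pi$ is the pointwise stabilizer of $\pi$ in $W_J$. For fixed $\tau'$, with sets $I',J'$, the coefficient of $m_{\tau'}$ in the last sum is
$$\sum_{K\subset I'\cap J}\frac{(-1)^{r_{\tau'}-r_\tau-|K|}}{W_{J'}(q^{-1})W_K(q^{-1})}=\frac{(-1)^{r_{\tau'}-r_\tau}}{W_{J'}(q^{-1})\,W_{I'\cap J}(q)}.$$
Together with (4.1.1) this gives (b). $\square$

**(4.3) A Riemann–Roch formula.** For a smooth variety with normal crossing boundary $\partial$, put $\Omega_q=\sum_p(-q)^p\,\Omega^p(\log\partial)(-\partial)$ in $K$-theory.

**(4.3.1) Lemma.** *Consider a smooth projective toroidal compactification of a reductive group of rank $r$. Let $\mathcal M$ be a globally generated line bundle on it, linearized for a central extension, whose weight polytope $P$ has dimension $r$. As a character of two copies of the maximal torus,*
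$$\chi(\Omega_q\otimes\mathcal M)=(1-q)^r\sum_{\lambda\in P^\circ\cap\Lambda^-}\frac{\mathbf R_\lambda(a)\,\mathbf R_\lambda(b^{-1})}{W_\lambda(q)}.$$

*Proof:* Replace $b$ by $b^{-1}$. For a maximal cone $\pi$ let $\mu_i$ be its generators, $\theta_i$ the dual basis, and $\lambda_\pi$ the vertex of $P$ at which they are minimal. By the fixed point formula, the left side is $(1-q)^r$ times
$$\Phi(a,b)=\sum_{w,w'\in W}(w,w')\Bigl[c(a)c(b)\sum_\pi e^{\lambda_\pi}(ab)\prod_i\frac{e^{\theta_i}(ab)}{1-e^{\theta_i}(ab)}\Bigr].$$
This is a symmetric Laurent polynomial in $b$. By the orthogonality of Hall–Littlewood polynomials [25], the coefficient of $\mathbf R_\lambda(b)/W_\lambda(q)$ in $\Phi$ is the coefficient of $e^\lambda(b)$ in $\Phi/c(b)$, expanded in the $e^\alpha(b)$, $\alpha>0$.

We may expand term by term in the direction of any general dominant vector $\xi$. The ratio $w'c/c$ is a power series in the $e^\beta$ with $\beta>0$ and $w'^{-1}\beta<0$. So the exponents of $b$ coming from $(w',\pi)$ are
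$$\lambda=w'\Bigl(\lambda_\pi+\sum n_i\theta_i\Bigr)+(\text{a sum of such }\beta),$$
where $n_i\ge1$ if $\langle w'\theta_i,\xi\rangle>0$, and $n_i\le0$ otherwise.

If some $n_i\le0$, then $\langle w'^{-1}\lambda,\mu_i\rangle\le\langle\lambda_\pi,\mu_i\rangle$, so $\lambda\notin P^\circ$. Thus $\lambda\in P^\circ$ occurs only when $w'^{-1}\xi\in\pi$. This means $w'=1$ and $\xi\in\pi$, and the coefficient is then $\mathbf R_\lambda(a)$.

If $\lambda\in\Lambda^-$ is not in $P^\circ$, choose a dominant $\xi_0\ne0$ with $\langle\lambda,\xi_0\rangle\le\min_P\xi_0$, and take $\xi$ close to $\xi_0$. Either some $\langle w'\theta_i,\xi_0\rangle$ is positive, or $-\xi_0\in w'\pi$ and $\xi_0$ attains its maximum on $P$ at $w'\lambda_\pi$. In both cases $\xi_0$ exceeds $\min_P\xi_0$ on every exponent. So $\lambda$ does not occur. $\square$

*Proof of (4.1.2)(c):* We argue as in [12], with $v=1$ and $q=u$. The specialization of $[X^\circ]$ is $\chi(\bar X,\Omega_q)$. Adding the divisor $f=0$ to the boundary multiplies $\Omega_q$ by $\mathcal L^{-1}(1-q)/(1-q\mathcal L^{-1})$. Since $e_\tau=(q-1)[X^\circ]-q[X^\circ-Y^\circ]$, we get
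$$e_\tau(q,1)=(q-1)\,\chi\Bigl(\frac{\Omega_q}{1-q\mathcal L^{-1}}\Bigr)=(1-q)\sum_{m\ge1}q^{-m}\chi(\Omega_q\otimes\mathcal L^m).$$
Apply Lemma 4.3.1 to the fibres of $\bar X\to H/Q\times H/Q^-$. Their group has rank $r-r_\tau-1$ and Weyl group $W_J$. For $\lambda\in\tau^*$, the Hall–Littlewood sum for $W_{I\cup J}$ is $W_I(q)$ times that for $W_J$. So the fixed point formula on each factor of the base turns the latter sum into $\mathbf R_\lambda/W_I(q)$. The result is $(-1)^{r-r_\tau}\check S_\tau$. $\square$

**(4.4) The stringy function of $Y$.**

**(4.4.1) Proposition.** *For the cone of a nef partition, $q^kE_{st}(Y)=\sum_\tau S_\tau e_\tau$.*

*Proof:* Pull $\bigoplus L_j^{-1}$ back to the resolution of $X$ used in (2.1). The sum of $\psi(f)$ over a fibre is $q^k$ at points of $\tilde Y$ and $0$ elsewhere. On the rays of the fan of the total space, $\delta$ takes the value $1$ at the $z_j$ and the values $a$ of (2.1) at the others. Expanding the denominators in Lemma 2.1.1 and using (1.2.1), we find
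$$q^kE_{st}(Y)=(q-1)^rW(q)^2\sum_\tau m_\tau\sum_{\mu\in\tau^\circ\cap N^+}\frac{q^{-\langle\delta,\mu\rangle}}{W_\mu(q^{-1})}.$$
Now apply (4.1.1). $\square$

## § 5. A Whittaker integral on the dual group.

In this section and the next we assume only (ii). Let $\check f$ be a general combination of the monomials $x_i,x_i'$ and $\Delta_\mu$, $\mu\in\check A$, on $V=V_H$. Our sums and integrals are unchanged by $\mathbb T(\mathbf Q)$, so we may take
$$\check f=\sum_i(x_i+x_i')+\sum_{\mu\in\check A}c_\mu\Delta_\mu$$
with general $c_\mu$. The cocharacter $(\delta,1,1)$ gives all monomials weight one.

We shall use the following standard fact. If $w^{-1}$ sends every simple root to a simple or a negative root, then $w=w_0w_K$, where $K$ is the set of simple roots so obtained.

**(5.1) The Steinberg module.** Give the functions on $\mathcal B(\mathbf F_q)$ the inner product in which each point has mass $q^{-\nu}$. The Steinberg module $\mathrm{St}$ is an irreducible submodule which restricts isomorphically to the functions on the cell $UB_-\simeq U$. Let $\eta_K\in\mathrm{St}$ restrict to $\psi_K=\psi(\sum_{i\in K}\chi_i)$, and put $\eta=\eta_\Pi$. Explicitly,
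$$\eta_K=\sum_{u\in U(\mathbf F_q)}\psi_K(u)\sum_{w\in W}(-1)^{\ell(w)}\,1_{uwB_-}.$$
The term $w$ survives exactly when $w$ is minimal in $W_Kw$. It then has absolute value $q^{\ell(w)}$ on $q^{\nu-\ell(w)}$ points. Hence $\|\eta_K\|^2=W(q)/W_K(q)$. For the same reason, any function on $\mathcal B(\mathbf F_q)$ transforming under $U$ like $\eta$ vanishes off the open cell. Schur orthogonality gives
$$\sum_{g\in\check H(\mathbf F_q)}|(\eta,g\eta_K)|^2=(q-1)^r\,W(q)^2/W_K(q).\tag{5.1.1}$$

Let $\langle\phi\rangle_{\check H}$ be the mean value of a function $\phi$ on $\check H(\mathbf F_q)$ with weights $|(\eta,g\eta)|^2$. Let $\check L_K$ be the standard Levi subgroup of type $K$. It has its own functions $\Delta_\mu$.

**(5.1.2) Lemma.** *Let $\phi$ be a function of the $\Delta_\mu$.*

*(a) $\sum_{V(\mathbf F_q)}\psi(\sum x_i+\sum x_i')\,\phi=(q-1)^rW(q)\,\langle\phi\rangle_{\check H}$.*

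*(b) The mean value of $\phi$ with weights $|(\eta,g\eta_K)|^2$ is $\langle\phi\rangle_{\check L_K}$.*

*(c) The mean values $\langle\ \rangle$ are preserved by pullback along a surjection of pinned groups with connected kernel.*

*Proof:* (a) Fix $\mathsf A_1=U$ and $\mathsf A_2=gU$. The sums over $\mathsf B$ and $\mathsf B'$ give $q^\nu(\eta,g\eta)$ and its conjugate. Now sum over $g$, divide by $|U(\mathbf F_q)|^2$, and use (5.1.1).

(b) If the weight of $g$ is nonzero, the characters of $\eta$ and $g\eta_K$ agree on $U\cap gUg^{-1}$. By the fact above, $g$ then lies in $B_+w_0\check Q$, where $\check Q=\check L_KU_{\check Q}$ is the standard parabolic. So $g=u\bar wlu'$ uniquely, with $w=w_0w_K$, $u\in U\cap wU_{\check Q}^-w^{-1}$, $l\in\check L_K$ and $u'\in U_{\check Q}$. Then $\Delta_\mu(g)$ is the function $\Delta_\mu$ of $\check L_K$ at $l$.

The $U_{\check Q}$-invariants of $\mathrm{St}$ form the Steinberg module of $\check L_K$. Conjugation by $\bar w$ respects the pinning of $\check L_K$. So the projection of $\bar w^{-1}\eta$ to these invariants is a multiple of $\eta_K$, and the weight of $g$ is proportional to $|(\eta_K,l\eta_K)|^2$.

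(c) The flag variety is the product of those of the image and of the kernel, and $(\eta,g\eta)$ factors accordingly. By Schur orthogonality, the sum of the squared modulus of the second factor over a coset of the kernel is independent of the coset. The map is onto on rational points by Lang's theorem. $\square$

**(5.2) The integral.** For $l\ge0$ let $\check f_l$ be obtained from $\check f$ by replacing each $\Delta_\mu$ with $\varpi^{l\langle2\rho,\mu\rangle}\Delta_\mu$. Let $\Omega_l\subset V(F)$ be the set where these modified monomials and the $x_i,x_i'$ lie in $O$. Put
$$\mathcal I_l(y)=q^d\int_{\Omega_l}\psi(\check f_l)\,y^{\operatorname{val}\Delta_z}\,|\omega|.$$

Since the monomials have weight one, they define a linear system on a rational quotient of $V$ by $\mathbf G_m$. Resolving it, we obtain a linear model $Z$ of $V$ with $Z(O)=\Omega_0$, up to measure zero. A power of $\Delta_z$ is a product of monomials, so $n_i\ge0$. If $a_i=0$, Lemma 2.2.1 gives a nonzero $\lambda\in\sigma^\vee$ with $n_i=\langle\lambda,z\rangle>0$. So (3.2.1) applies, and $\mathcal I_0$ converges absolutely for $|y|<1$. So does $\mathcal I_l$, because $\Omega_l$ lies in a $\mathbf G_m(F)$-translate of $\Omega_0$.

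Let $P_l$ be the polyhedron of antidominant $\lambda$ with $\lambda+2l\rho\ge0$ on $\sigma^+$. For such $\lambda$ let $\pi(\lambda)$ be the face of $\sigma^+$ on which $\lambda+2l\rho$ vanishes. Let $\check L_\lambda$ be the Levi subgroup with Weyl group $W_\lambda$.

**(5.2.1) Theorem.**
$$\mathcal I_l(y)=(q-1)^r\sum_{\lambda\in P_l\cap\Lambda}y^{\langle\lambda,z\rangle}\,\frac{R_\lambda(q)^2}{W_\lambda(q)}\,\Bigl\langle\psi\Bigl(\sum_{\mu\in\check A\cap\pi(\lambda)}c_\mu\Delta_\mu\Bigr)\Bigr\rangle_{\check L_\lambda}.$$

**(5.3) Proof of Theorem 5.2.1.** The group $\check H(F)$ acts unitarily on half-densities on $\mathcal B(F)$. Let $\Gamma$ be the kernel of $\check H(O)\to\check H(\mathbf F_q)$. The $\Gamma$-fixed vectors are the functions on $\mathcal B(\mathbf F_q)$. Put $\chi=\sum\chi_i$, and let $U_0\subset U(F)$ be the normal subgroup on which all $\chi_i$ are integral. Define a half-density by
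$$\kappa(uB_-)=\psi(\chi(u))\,1_{U_0}(u)\,|du|^{1/2}.$$

*Step 1: the averages of $\kappa$.* First, $\kappa$ is integrable against smooth half-densities. To see this, note that the product of $|du|^{1/2}$ with a smooth half-density is bounded by the logarithmic form of Lusztig's chart. On a resolution it can therefore fail to be integrable only along toric divisors of that chart. There each $\chi_i$ is a sum of coordinates, and every coordinate occurs in one of them. If all $\chi_i$ are regular along a toric divisor, then so are all coordinates. The centre of that divisor then meets the open cell, where the density is smooth. So no such divisor causes divergence on $U_0$.

For $u\in U(F)$, the $\Gamma$-average of $u\kappa$ transforms under $U(O)$ like $\eta$. By (5.1) it is determined by its restriction to $U(O)B_-$. Hence
$$\text{the $\Gamma$-average of $\kappa$ is $\eta$, and that of $u\kappa$ is $0$ for $u\notin U_0$.}\tag{5.3.1}$$

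*Step 2: unfolding.* Let $\mathcal K_U=\sum_{u\in U(F)/U_0}u\kappa\otimes\overline{u\kappa}$, and let $\mathcal K_{gU}$ be its translate by $g$. Thus $\mathcal K_{\mathsf A}(\mathsf B,\mathsf B')$ equals $\psi(\chi_{\mathsf A}(\mathsf B,\mathsf B'))\,|d\mathsf B_{\mathsf A}d\mathsf B'_{\mathsf A}|^{1/2}$ if all $\chi_{\mathsf A,i}(\mathsf B,\mathsf B')$ are integral, and is zero otherwise. Normalize $\mathsf A_1=U$ and let $\mathsf B$ run over $U(O)B_-$, which has measure one. By (1.3.1),
$$\mathcal I_l=q^d\int_{\mathcal A(F)}\phi(\mathsf A)\iint\eta(\mathsf B)\,\overline{\kappa(\mathsf B')}\;\overline{\mathcal K_{\mathsf A}(\mathsf B,\mathsf B')}\;d\mathsf A.\tag{5.3.2}$$
Here $\phi$ collects all the factors involving the $\Delta_\mu$, including their integrality conditions. Write $\mathsf A=g\varpi^\lambda U$ with $g\in\check H(O)$. Then $\Delta_\mu(\mathsf A)=\varpi^{\langle\lambda,\mu\rangle}\Delta_\mu(g)$. The measure is $d\mathsf A=q^{-\langle\lambda,2\rho^\vee\rangle}dg$, where $\Gamma$ has volume $q^{-d}$.

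*Step 3: only $\lambda\in P_l$ contribute.* Let $\gamma\in U(O)\Gamma$ fix $\mathsf A$, with all $\chi_{\mathsf A,i}(\gamma)$ integral. The substitution $\mathsf B\mapsto\gamma\mathsf B$ shows that the inner integral in (5.3.2) vanishes unless
$$\psi(\chi(\gamma\bmod\Gamma))=\psi(\chi_{\mathsf A}(\gamma)).$$
We have $\chi_{\mathsf A,i}(gug^{-1})=\varpi^{-\langle\lambda,\alpha_i^\vee\rangle}\chi_i(u)$. If $\langle\lambda,\alpha_i^\vee\rangle>0$, the condition fails for some $\gamma\in\Gamma$. So we may assume $\lambda\in\Lambda^-$. Let $W_\lambda=W_K$. The condition now implies that the characters of $\eta$ and $g\eta_K$ agree on $U\cap gUg^{-1}$ over $\mathbf F_q$. As in (5.1.2)(b), it follows that $\Delta_\mu(g)$ is a unit for all $W_K$-fixed $\mu\in N^+$.

Suppose also that $\phi(\mathsf A)\ne0$. Since $\Delta_{\mu+\mu'}=\Delta_\mu\Delta_{\mu'}$, we have $\operatorname{val}\Delta_\mu(\mathsf A)\ge-l\langle2\rho,\mu\rangle$ for all $\mu\in\sigma^+\cap N$. So $\lambda+2l\rho\ge0$ on the $W_K$-fixed part of $\sigma^+$. For any $\mu\in\sigma^+$, its $W_K$-average $\bar\mu$ lies in $\sigma^+$, and $\mu-\bar\mu$ is a nonnegative combination of the $\alpha_i^\vee$, $i\in K$. Therefore
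$$\langle\lambda+2l\rho,\mu\rangle\ge\langle\lambda+2l\rho,\bar\mu\rangle\ge0,\tag{5.3.3}$$
and $\lambda\in P_l$.

*Step 4: reduction to a finite sum.* Fix $\lambda\in P_l$. Then $\phi(g\varpi^\lambda U)$ equals $y^{\langle\lambda,z\rangle}\psi(\sum_{\mu\in\check A\cap\pi(\lambda)}c_\mu\Delta_\mu(g))$ for all $g$, and depends only on $g\bmod\Gamma$. Translate $\mathsf B,\mathsf B'$ by $g$ and average $g$ over its $\Gamma$-coset. By (5.3.1) this replaces $\kappa$ by $\eta$. The contribution of $\lambda$ becomes
$$q^{-\langle\lambda,2\rho^\vee\rangle}\sum_{g\in\check H(\mathbf F_q)}\phi(g\varpi^\lambda U)\sum_{u\in U(F)/U_0}|(\varpi^{-\lambda}g^{-1}\eta,\,u\kappa)|^2.$$
The vector $\varpi^{-\lambda}g^{-1}\eta$ is fixed by $\Gamma\cap B_-$, and $u\kappa$ is fixed by $\Gamma\cap U$. Since $\Gamma=(\Gamma\cap U)(\Gamma\cap B_-)$, we may replace $u\kappa$ by its $\Gamma$-average. By (5.3.1) the inner sum is $|(\varpi^{-\lambda}g^{-1}\eta,\eta)|^2$.

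*Step 5: evaluation.* The functional $\zeta\mapsto(\varpi^{-\lambda}\zeta,\eta)$ on $\mathrm{St}$ transforms under $U(\mathbf F_q)$ like $\zeta\mapsto(\zeta,\eta_K)$. So it equals $\Psi(\lambda)\,(\zeta,\eta_K)$ for some number $\Psi(\lambda)$.

Let $\zeta_0\in\mathrm{St}$ represent evaluation at $B_-$. It spans the $B_-$-invariants of $\mathrm{St}$, and $(\zeta_0,\eta_K)=(\zeta_0,\eta)=1$. The vector $\varpi^{-\lambda}\zeta_0$ is fixed by $B_-(O)$, so its projection to $\mathrm{St}$ is a multiple of $\zeta_0$. Hence
$$\Psi(\lambda)=(\varpi^{-\lambda}\zeta_0,\zeta_0)/(\zeta_0,\zeta_0).$$

This is the spherical function of the Iwahori–Hecke algebra for the sign character of the finite Hecke algebra, at the trivial parameter. For the trivial character, Macdonald's formula [25] [27] gives the value $q^{\langle\lambda,\rho^\vee\rangle}R_\lambda(q^{-1})/W(q^{-1})$. The substitution $q^{1/2}\mapsto-q^{-1/2}$ preserves the normalized Bernstein presentation and exchanges the two characters. So in our case
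$$|\Psi(\lambda)|=q^{\langle\lambda,\rho^\vee\rangle}\,|R_\lambda(q)|/W(q).$$
(Compare Li's formula for Whittaker functions [24].) The contribution of $\lambda$ is therefore
$$\frac{R_\lambda(q)^2}{W(q)^2}\sum_g\phi(g\varpi^\lambda U)\,|(\eta,g\eta_K)|^2.$$
The theorem follows from (5.1.1) and Lemma 5.1.2 (b). $\square$

**(5.4) The stringy function of $\check Y$.** For a face $\tau$, the pair $(H_\tau,\tau)$ again satisfies (ii), with the set $\check A\cap\tau$. Let $\check e_\tau=e(V_{H_\tau})$, formed with the coefficients $c_\mu$, $\mu\in\tau$. For $\tau=0$ this is $1$.

Take $l=0$ and $\lambda\in\tau_K^*$. Then $\pi(\lambda)=\tau\cap\sigma^+$, and $\check L_\lambda$ maps onto $\check H_\tau$ with connected kernel. By Lemma 5.1.2 (a) and (c), Theorem 5.2.1 becomes
$$\mathcal I_0(y)=\sum_\tau\check e_\tau\,\frac{(q-1)^{r-r_\tau}}{W_I(q)^2}\sum_{K\subset J}\frac1{W_K(q)}\sum_{\lambda\in\tau_K^*\cap\Lambda}R_\lambda(q)^2\,y^{\langle\lambda,z\rangle}.\tag{5.4.1}$$

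**(5.4.2) Proposition.** *For the cone of a nef partition, $q^kE_{st}(\check Y)=\sum_\tau\check e_\tau\check S_\tau$.*

*Proof:* The right side is $\mathcal I_0(q^{-1})$. We compute it by (3.2.1) on the total space of $\bigoplus\mathcal O(-P_j)$ over the resolution in (2.3). By (3.4.1), the integral points of this space form $\Omega_0$. The variables $X_i$ equal $q$ for the coordinate hyperplanes of the bundle, and $q^{a'(E)}$ for the other divisors. The sum of $\psi(\check f)$ over a fibre is $q^k$ on the complete intersection and $0$ elsewhere. So we obtain $q^k$ times the expression in Lemma 2.1.1. $\square$

## § 6. The dual exponential sums.

**(6.0.1) Proposition.** *(a) The polynomial $\check e_\tau(u,v)$ has total degree at most $d_\tau$.*

*(b) $q^{d_\tau}\check e_\tau^*=\sum_{\tau'}(-1)^{r_\tau-r_{\tau'}}\,\check e_{\tau'}\,\bar\Theta_{\tau'\tau}$.*

*(c) $\check e_\tau(u,1)=(-1)^{r_\tau}S_\tau(u)$.*

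These statements concern only the pair $(H_\tau,\tau)$. So we assume $\tau=\sigma\ne0$. By (5.4.1) we have $\check e_\sigma=\mathcal I_0(0)$.

We use the following consequence of Ehrhart–Stanley reciprocity. Let $C$ be a relatively open rational cone, $\deg$ an integral linear form positive on $\bar C-\{0\}$, and $p$ a polynomial. Then the sum of $p(\lambda)y^{\deg\lambda}$ over the lattice points of $C$ is a rational function, with value $(-1)^{\dim C}p(0)$ at $y=\infty$.

**(6.1) Proof of (b).** Applying (3.2.2) to the linear model of (5.2), we get $q^d\mathcal I_0(y^{-1})^*=\mathcal I_0(y)$. So $q^d\check e_\sigma^*=\mathcal I_0(\infty)$. By (5.4.1), reciprocity and (1.1.1),
$$\mathcal I_0(\infty)=\sum_\tau\check e_\tau\,(1-q)^{r-r_\tau}\frac{W(q)^2}{W_I(q)^2\,W_J(q^{-1})}.$$
In view of (3.3.1), this is (b). $\square$

**(6.2) Proof of (c).** Put
$$\mathcal J(y)=-\lim_{\theta\to\infty}\sum_{l\ge1}\mathcal I_l(y)\,\theta^l,$$
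the limit being that of a rational function of $\theta$.

**(6.2.1) Lemma.** *$\mathcal J(y)$ and $\mathcal I_0(y)$ have the same specialization at $v=1$.*

*Proof:* Consider on $V\times\mathbf A^1$ the monomials $x_i,x_i',s^{\langle2\rho,\mu\rangle}\Delta_\mu$ and the form $\omega\wedge ds$. Resolve as in (5.2), over a neighbourhood of $s=0$. We get a line bundle over a smooth variety projective over that neighbourhood. Include the fibre $s=0$ in the normal crossing divisor, and write it as $\sum N_iE_i$. The components with $N_i=0$ cut out a linear model on the general fibre.

The integral $\mathcal I_l$ is taken over the fibre $s=\varpi^l$, and does not change when $s$ varies in $\varpi^l(1+\varpi O)$. Summing over residue discs, as in [13, §3], gives
$$\sum_{l\ge1}\mathcal I_l\theta^l=\sum_Se(\tilde E_S^\circ)\,(q-1)^{|S|-1}\prod_{i\in S}\frac{q^{N_i-a_i}y^{n_i}\theta^{N_i}}{1-q^{N_i-a_i}y^{n_i}\theta^{N_i}}.$$
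Here $S$ contains at least one index with $N_i>0$, and $\tilde E_S^\circ$ is the usual cover of $E_S^\circ$ of degree $\gcd_{i\in S}N_i$. As $\theta\to\infty$, each factor with $N_i>0$ tends to $-1$. So $\mathcal J$ is the expression (3.2.1) for the general fibre, with each stratum replaced by its motivic nearby fibre.

As in (3.2), only smooth projective families are involved: the closed strata of the base and their intersections with $\check f=0$. For such a family the nearby fibre has the $E$-polynomial of the limit mixed Hodge structure [13] [28, §11.2]. The limit Hodge filtration has the same dimensions as that of the general fibre. These dimensions are what the specialization $v=1$ records. $\square$

We now compute $\mathcal J(0)$ from Theorem 5.2.1. For $l\ge1$ we have $P_l=lP_1$, and the first inequality in (5.3.3) is strict unless $\mu=\bar\mu$. So $\pi=\pi(\lambda)$ is fixed pointwise by $W_\lambda$. By Lemma 5.1.2 (c), the mean value in the theorem is then the ordinary mean $m(\pi)$ of $\psi(\sum_{\mu\in\check A\cap\pi}c_\mu t^\mu)$ over the torus with character lattice $N\cap\operatorname{span}\pi$. Proposition 4.1.2 (c) for this torus gives
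$$m(\pi)|_{v=1}=(-1)^{\dim\pi}\sum_{\mu\in\pi^\circ\cap N}u^{-\langle\delta,\mu\rangle}.\tag{6.2.2}$$

A vertex $\lambda$ of $P_1$ equals the $W_\lambda$-average of $-2\rho$, since that average satisfies all the equalities defining $\lambda$. So $z$ vanishes at all vertices. It is positive on the nonzero vectors of the recession cone. Hence the denominators in $\sum\mathcal I_l\theta^l$ are products of factors $1-\theta^a$ and $1-y^b$, and we may put $y=0$ before taking the limit.

This leaves the $\lambda$ with $z\in\pi(\lambda)$. For these, $\pi(\lambda)$ is the closure of one of the cones $\sigma_K$ of (3.3), and
$$\lambda=-2l\rho+\sum_{i\in K}t_i\alpha_i,\qquad t_i>0.$$
Such $\lambda$ form the antidominant part of the relative interior of the convex hull of $W_K(-2l\rho)$. Those with stabilizer $W_{K'}$, $K'\subset K$, form a relatively open polytope of dimension $|K|-|K'|$. Reciprocity for the cones over these polytopes gives
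$$\mathcal J(0)=(q-1)^rW(q)^2\sum_{K'\subset K}\frac{(-1)^{|K|-|K'|}m(\bar\sigma_K)}{W_{K'}(q)}=(q-1)^rW(q)^2\sum_K\frac{(-1)^{|K|}m(\bar\sigma_K)}{W_K(q^{-1})}.$$
By (6.2.2) this specializes to $(-1)^rS_\sigma(u)$, and (c) follows. $\square$

**(6.3) A vanishing lemma.** For (a) we work over $\mathbf C$, with holonomic $\mathcal D$-modules. We write $H^*(Z,e^w)$ for twisted de Rham cohomology, and $H_c^*$ for the dual theory. For minuscule parabolics, statements like the next one follow from the theory of Kloosterman sheaves [11] [23].

**(6.3.1) Lemma.** *Let $\check Q=\check LU_{\check Q}$ be a standard parabolic, and put $U_L=U\cap\check L$. Let $\mathsf A_1,\mathsf A_2$ have stabilizers $U_LU_{\check Q}$ and $U_LU_{\check Q}^-$, and suppose that $\chi_{\mathsf A_1}=\chi_{\mathsf A_2}$ on $U_L$. Let $\mathcal R$ be the variety of flags opposite to both. Fix $\mathsf B_0\in\mathcal R$ and put*
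$$\varphi(\mathsf B)=\chi_{\mathsf A_1}(\mathsf B,\mathsf B_0)-\chi_{\mathsf A_2}(\mathsf B,\mathsf B_0).$$
*Then $H^*(\mathcal R,e^{\pm\varphi})$ is concentrated in degree $\nu-\dim U_L$.*

*Proof:* Let $\mathfrak g,\mathfrak l$ be the Lie algebras of $\check H,\check L$, and $\mathfrak u_1,\mathfrak u_2$ those of the stabilizers. Denote the two characters, taken with a common sign, by $\chi^1,\chi^2$. Let $\mathfrak z_+$ be the augmentation ideal of the centre $Z(\mathfrak g)$ of $U\mathfrak g$. Put
$$\mathsf M_j=U\mathfrak g\otimes_{U\mathfrak u_j}\mathbf C_{\chi^j},\qquad \mathsf Y_j=\mathsf M_j/\mathfrak z_+\mathsf M_j.$$

The exponential module on the cell opposite to $\mathsf A_j$ has equal $!$- and $*$-extensions to $\mathcal B$, with global sections $\mathsf Y_j$ [26]. Also, $U\mathfrak g$ is free over $Z(\mathfrak g)\otimes U\mathfrak u_j$ [22]. By Beilinson–Bernstein localization, the cohomology in question is therefore
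$$\operatorname{Ext}^*_{U\mathfrak g/\mathfrak z_+}(\mathsf Y_1,\mathsf Y_2)=H^*(\mathfrak u_1,\mathsf Y_2\otimes\mathbf C_{-\chi^1}).$$

First replace $\mathsf Y_2$ by $\mathsf M_2$. This module is free over $U\mathfrak u_{\check Q}$, and its twisted coinvariants are $\mathsf M_L=U\mathfrak l\otimes_{U\mathfrak u_L}\mathbf C_{\chi^1}$. By [22], the twisted $\mathfrak u_L$-cohomology of $\mathsf M_L$ is $Z(\mathfrak l)\cdot1$, in degree zero. So the cohomology of $\mathsf M_2$ is $Z(\mathfrak l)$, placed in degree $\dim U_{\check Q}=\nu-\dim U_L$. By the Koszul resolution of $\mathsf Y_2$, it suffices to show that this space is free over $Z(\mathfrak g)$.

Use the Kazhdan filtration. The Cartan subalgebra has degree $1$. The root vector of a root $\beta$ has degree $1-\operatorname{ht}_L\beta$, where $\operatorname{ht}_L$ is the pairing with half the sum of the positive coroots of $\check L$. The induced filtration of $Z(\mathfrak l)\subset\mathsf M_L$ is the usual one [22].

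For $\zeta\in Z(\mathfrak g)$ and $m\in Z(\mathfrak l)$, write $\zeta m$ as a sum of ordered products $n^+ln^-$, with $l\in U\mathfrak l$ and $n^\pm$ monomials in root vectors of $\mathfrak u_{\check Q}^\pm$. The part with $n^\pm=1$ is $m$ times the Harish-Chandra image of $\zeta$. Any other term contributes $\chi^1(n^+)\chi^2(n^-)\,l$. This vanishes unless all factors of $n^+$ and $n^-$ are simple root vectors of $\mathfrak u_1$ and $\mathfrak u_2$ respectively. Such factors have $\operatorname{ht}_L\le0$, hence positive degree, and so $l$ has lower degree. The associated graded module is thus $S(\mathfrak t)^{W_L}$, which is free over $S(\mathfrak t)^W$. $\square$

**(6.4) Proof of (a).** Stratify $V$ by the relative position $w$ of $\mathsf A_1,\mathsf A_2$. With $\mathsf A_1=U$ and $\mathsf A_2=\bar wtU$, the stratum is
$$V_w=(\check T\times\mathcal R\times\mathcal R)/U_w,\qquad U_w=U\cap wUw^{-1},$$
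where $\mathcal R$ consists of the flags opposite to both. On it
$$\check f=\varphi_t(\mathsf B)-\varphi_t(\mathsf B')+\sum c_\mu\Delta_\mu(\bar wt),$$
with $\varphi_t$ defined as in Lemma 6.3.1.

The group $U_w$ shifts $\varphi_t$ by the character $\chi_{\mathsf A_1}-\chi_{\mathsf A_2}$. So $H_c^*(\mathcal R,e^{\varphi_t})=0$ unless this character is zero. In that case $w=w_0w_K$, $\dim U_w=\nu_K$, and $t$ lies in the centre $Z_K$ of $\check L_K$. By Lemma 6.3.1 and duality, $H_c^*(\mathcal R,e^{\pm\varphi_t})$ then lies in degree $\nu+\nu_K$. Hence the $!$-image of $e^{\varphi_t(\mathsf B)-\varphi_t(\mathsf B')}$ under $V_w\to\check T$ is supported on $Z_K$, with stalks in degree $2(\nu+\nu_K)-2\nu_K=2\nu$. It therefore lies in perverse degrees at most $2\nu+r=d$.

On $Z_K$ we have $\Delta_\mu(\bar wt)=t^\mu$ for $\mu\in\check A\cap\bar\sigma_K$, and these $\mu$ span the $W_K$-fixed subspace. So the map $(\Delta_\mu):Z_K\to\mathbf A^{\check A}$ is quasi-finite, and its $!$-image preserves the bound on perverse degrees. The Fourier transform is exact. Its stalk at a general point $(c_\mu)$ shows that $H_c^j(V_w,e^{\check f})=0$ for $j>d$. The same follows for $V$, and by duality $H^j(V,e^{-\check f})=0$ for $j<d$.

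Twisted de Rham cohomology is the cohomology relative to a general fibre [17]. Here all nonzero fibres are isomorphic to $V_1=\check f^{-1}(1)$, and $V-\check f^{-1}(0)=\mathbf G_m\times V_1$. So $H^j(V)\to H^j(V_1)$ is bijective for $j<d-1$ and injective for $j=d-1$.

A class of weight $d-1$ in $H^{d-1}(V_1)$ pulls back to a class of lowest weight on $\mathbf G_m\times V_1$, and therefore extends to $V$. So the cokernel in degree $d-1$ has weights at least $d$. So do the cohomology groups of the smooth varieties $V,V_1$ in degrees $j\ge d$. By Poincaré duality, $\check e_\sigma=[V]-q[V_1]$ has total degree at most $d$. $\square$

## § 7. Proof of the duality.

**(7.1) The pure parts.** We return to the cone of a nef partition. Regard $e=(e_\tau)$ and $\check S$ as columns, and $\check e$ and $S$ as rows. Put $\bar e_\tau=q^{d-d_\tau}e_\tau^*$ and $\bar{\check e}_\tau=q^{d_\tau}\check e_\tau^*$. Let $\varepsilon$ be the diagonal matrix with entries $(-1)^{r_\tau}$. Propositions 4.1.2 and 6.0.1 say that
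$$\bar e=\Theta e,\qquad\bar{\check e}=\check e\,\varepsilon\bar\Theta\varepsilon,\qquad e|_{v=1}=(-1)^r\varepsilon\check S,\qquad\check e|_{v=1}=S\varepsilon.$$
In particular, $S_\tau$ and $\check S_\tau$ are polynomials. By (4.4.1) and (5.4.2), so are $q^kE_{st}(Y)$ and $q^kE_{st}(\check Y)$. The denominators in Lemma 2.1.1 are prime to $uv$, so both stringy functions are polynomials.

Since $\bar\Theta\Theta=1$, the Kazhdan–Lusztig–Stanley recursion [30] gives a unitriangular matrix $C$ over $\mathbf Z[q]$ with
$$\bar C\,\Theta=C,\qquad\deg_qC_{\tau\tau'}<\tfrac12(d_{\tau'}-d_\tau)\quad\text{for }\tau\ne\tau'.$$
The inverse satisfies the same bounds, and $\bar\Theta\bar C^{-1}=C^{-1}$. Put
$$h=SC^{-1},\qquad\check h=\varepsilon C\varepsilon\check S.$$

The vectors $Ce$ and $\check e\,\varepsilon C^{-1}\varepsilon$ are bar-invariant. By parts (a) of the two propositions, their entries have total degrees at most $d-d_\tau$ and $d_\tau$. The bar operation reflects total degrees about exactly these values. So the entries are homogeneous, and are determined by their values at $v=1$:
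$$(Ce)_\tau=(-1)^{r-r_\tau}v^{d-d_\tau}\check h_\tau(u/v),\qquad(\check e\,\varepsilon C^{-1}\varepsilon)_\tau=(-1)^{r_\tau}v^{d_\tau}h_\tau(u/v).$$

**(7.2) End of the proof of Theorem 1.4.1.** We have $Se=h\cdot Ce$ and $\check e\check S=(\check e\,\varepsilon C^{-1}\varepsilon)\cdot\check h$. Note that $d\equiv r$ and $d_\tau\equiv r_\tau$ modulo $2$, and that $E$-polynomials are symmetric in $u,v$. So (4.4.1) and (5.4.2) become
$$(uv)^kE_{st}(Y;u,v)=\sum_\tau(-u)^{d-d_\tau}\,h_\tau(uv)\,\check h_\tau(v/u),$$
$$(uv)^kE_{st}(\check Y;u,v)=\sum_\tau(-u)^{d_\tau}\,h_\tau(v/u)\,\check h_\tau(uv).$$
Replace $u$ by $u^{-1}$ in the first right side and multiply by $(-u)^d$. The result is the second right side. Since $d=n+k$, this is the asserted identity. $\square$

## § 8. Examples.

**(8.1) Tori.** If $G$ is a torus, then $V_G$ is the dual torus and the $\Delta_\mu$ are its characters. We recover the construction of [1] [7] and the theorem of [4]. The formulas of (7.2) take the form found by Borisov and Mavlyutov [8].

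**(8.2) Wonderful compactifications.** Let $G$ be adjoint and let $X$ be its wonderful compactification. It is smooth and Fano [10], so the partition with one part is nef. The mirror of a smooth anticanonical hypersurface in $X$ is birational to the hypersurface
$$\sum_{i\in\Pi}\bigl(a_i\,\chi_i([g]_+)+b_i\,\chi_i([g^{-1}]_+)+c_i\,\Delta_i(g)\bigr)=1$$
in the simply connected group $\check G$. Here the $\Delta_i$ are the corner minors of the fundamental representations. For $E_8$ this is a mirror pair of dimension $247$.

For $G=PGL_2$ we have $X=\mathbf P^3$. Writing $g=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in SL_2$, the equation takes the form
$$c_1\frac bd+c_2\frac ba+c_3\frac{ad-1}{b}=1.$$
Its four Laurent monomials have constant product. This is the classical mirror of the quartic surface.

For $G=PGL_3$, the variety $X$ is the space of complete collineations of the plane. Its two boundary divisors satisfy $D_1+D_2\sim S_1+S_2$. So $\{S_1\},\{S_1'\},\{S_2\},\{S_2'\},\{D_1,D_2\}$ is a nef partition, and $Y$ is a smooth Calabi–Yau threefold. Its mirror is cut out in $SL_3$ by giving general values to $x_1,x_1',x_2,x_2'$ and imposing
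$$c_1g_{31}+c_2(g_{21}g_{32}-g_{22}g_{31})=1.$$

**(8.3) The toroidal hypothesis cannot be dropped.** Let $X_0$ be the quadric $\det x=s^2$ in the projective space with coordinates $(x,s,t)\in\mathrm{Mat}_2\oplus\mathbf C^2$. It is an equivariant compactification of $SL_2\times\mathbf G_m$ with one singular point. So $X_0\times\mathbf P^1$ is a Gorenstein Fano compactification of $SL_2\times\mathbf G_m^2$.

A general anticanonical hypersurface $Y$ in it is a Calabi–Yau fourfold with two ordinary double points. Each contributes
$$\frac{1+q+q^2+q^3}{1+q+q^2},\qquad q=uv,$$
to $E_{st}(Y)$. Hence $E_{st}(Y;u^{-1},v)$ has a pole along $u^2+uv+v^2=0$. The denominator of a stringy $E$-function is a polynomial in $uv$. So no Calabi–Yau variety $\check Y$ satisfies (0.1) for this $Y$.
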